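\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pair}[2]{\langle#1,#2\rangle}

\begin{document}

\title[Fields of definition of torsion]{Fields of definition of torsion on elliptic curves without fibres of type III}
\author{Claude}
\date{Autonomous unpublished manuscript}

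\begin{abstract}
We answer Serre's uniformity question affirmatively for elliptic curves over $\Q$ with no fibre of Kodaira type III or III$^*$. For any elliptic curve over $\Q$ without complex multiplication, we bound the non-surjective primes by a polynomial in the product of the primes of these two types. Both statements follow from a theorem on points of non-split Cartan modular curves over imaginary quadratic fields. Its proof combines Kolyvagin's rank one theorem with a Vojta inequality on $X(p)\times X(p)$.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve $E$ over $\Q$ acquires a subgroup $C_p\times C_p$ over exactly those number fields that contain $\Q(E[p])$. The Galois group of this field is the image of the representation $\rho_{E,p}\colon\Gal(\overline\Q/\Q)\to\mathrm{GL}_2(\F_p)$. Bruin and Najman \cite{BN} showed that prescribing a torsion subgroup can force an elliptic curve to be a base change from $\Q$. Here we start with a base change and ask what the torsion forces on the field. If $E$ has no complex multiplication (CM), Serre \cite{Se72} proved that $\rho_{E,p}$ is surjective for large $p$, and he asked whether the bound can be taken independent of $E$.

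The first uniform result is due to Mazur \cite{Ma}, who treated semistable curves. By \cite{Ma,Se81,BPR}, a non-surjective image with $p>37$ lies in the normalizer of a non-split Cartan subgroup, and by \cite{FL} it is the whole normalizer. Lemos \cite{Le}, building on \cite{DM}, excluded this for curves with a rational isogeny. For general $E$ there are bounds polynomial in the product of all the bad primes \cite{Kr,Zy}.

Let $m(E)$ be the product of the primes $\ell\ge5$ at which $E$ has Kodaira type III or III$^*$. These are the primes $\ell\ge5$ at which $j(E)-1728$ has positive odd valuation. We prove two theorems, in which $A$ is an absolute constant.

\begin{theorem}\label{thm:Q}
If $E$ is an elliptic curve over $\Q$ without CM, then $\rho_{E,p}$ is surjective for every prime $p>(24\,m(E))^A$. In particular, Serre's question has a positive answer for the curves with $m(E)=1$.
\end{theorem}

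\begin{theorem}\label{thm:K}
Let $K$ be an imaginary quadratic field of discriminant $\Delta$, and let $p>|\Delta|^A$ be prime. Every elliptic curve over $K$ whose mod $p$ image lies in a non-split Cartan subgroup has CM.
\end{theorem}

A curve with $m(E)=1$ may have any number of fibres of types I$_n$, I$_n^*$, II, IV, IV$^*$ and II$^*$. We do not settle Serre's question for curves with unbounded $m(E)$, and we do not compute $A$.

Section 2 proves Theorem \ref{thm:K} for class number greater than one. This case is elementary and follows the method of Momose \cite{Mo} and of Larson and Vaintrob \cite{LV}; for fixed $K$ it is already known, see \cite[Corollary 4.5]{Fl}. Section 3 treats the nine fields of class number one. Over these fields CM curves with such an image exist, and we need a different argument.

The argument runs as follows. A counterexample gives a point $x$ of $X(p)$ on which Galois acts through a torus $T$ of order $p+1$, and there is a Heegner divisor $Y$ with the same action. By Kolyvagin's method, $x$ and $Y$ are proportional in almost every eigenspace of $T$ and the Hecke algebra. Hence $x$ correlates with the translates of $Y$ in the N\'eron--Tate pairing. We show that this correlation is impossible, using the methods of Mumford \cite{Mu} and Vojta \cite{Vo91}. Vojta's method normally needs two points of large height. Here the $\asymp p^3$ automorphisms of $X(p)$ turn one pair of points into so many that a Heegner point can serve as the second point.

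The use of a known point in this way goes back to the anchor pairs of Thue and Bombieri \cite{Bo}. Automorphisms were combined with Mumford's inequality in \cite{GP}. Heights on squares of modular curves were studied in \cite{Pa}, and rank one quotients were applied to rational points in \cite{DL}.

\section{Non-split Cartan images in class number greater than one}

From now on $p$ is a prime larger than a suitable absolute constant. Let $\theta$ be a fundamental character of level $2$ of the inertia group of $\Q_p$. Valuations above $p$ are normalized by $v(p)=1$. The first lemma is contained in Serre's local analysis \cite[\S1]{Se72}.

\begin{lemma}\label{lem:local}
Let $F/\Q_p$ be finite with ramification index at most $2$. Let $E/F$ have mod $p$ image in the normalizer of a non-split Cartan subgroup $C$. Then $E$ has good supersingular reduction over an extension $L$ with $e(L/F)\in\{1,2,3,4,6\}$, and all non-zero points of $E[p]$ have valuation $1/(p^2-1)$ in the formal group. The inertia group $I_L$ acts with eigenvalues $\theta$ and $\theta^p$, and $I_F$ maps into $C$.
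\end{lemma}

\begin{proof}
Choose such an $L$ over which $E$ is semistable, and let $e\le12$ be its absolute ramification index. The image has order prime to $p$, so wild inertia acts trivially. An element of the normalizer with eigenvalues in $\F_p$ is scalar or has trace zero. This excludes ordinary and multiplicative reduction, where the eigenvalues on $I_L$ are $1$ and the cyclotomic character.

If the Newton polygon of $[p]$ had two slopes, some torsion point would have valuation $k/(ep(p-1))$ with $0<k<e$, and there would be wild ramification. So it has the single slope $1/(p^2-1)$, which gives the action of $I_L$. The image of $I_F$ is cyclic, of projective order at least $(p+1)/12>2$, so it lies in $C$.
\end{proof}

Let $E/K$ be as in Theorem \ref{thm:K}, and let $\OO$ be the ring of integers of $K$. We view the mod $p$ representation as a character $\rho\colon\Gal(\overline\Q/K)\to\F_{p^2}^\times$.

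\begin{lemma}\label{lem:char}
The prime $p$ is inert in $K$, and $\rho^{12}$ is unramified outside $p$. For one of the two identifications $\F_{p^2}=\OO/p$, we have $\rho^{12}((\lambda))=\lambda^{12}$ for all $\lambda\in\OO$ prime to $p$.
\end{lemma}

\begin{proof}
If a prime above $p$ had residue field $\F_p$, then $\rho^{p-1}$ would be unramified there, contrary to Lemma \ref{lem:local}. Away from $p$, inertia acts through a cyclic group of order $1$, $2$, $3$, $4$ or $6$. At $p$, we have $\rho^{12}=\theta^{12}$ on inertia, up to conjugation. Class field theory gives the formula.
\end{proof}

\begin{proposition}\label{prop:easy}
Theorem \ref{thm:K} holds when $K$ has class number greater than one.
\end{proposition}

\begin{proof}
By Linnik's theorem for ideal classes \cite{We}, there are primes $\mathfrak l_1,\mathfrak l_2$ above distinct split primes $\ell_1,\ell_2\le|\Delta|^{O(1)}$ such that $\mathfrak l_1$ is not principal and $\mathfrak l_1\mathfrak l_2=(\lambda)$. The value of $\rho$ at a Frobenius element for $\mathfrak l_i$ is the reduction of an algebraic integer $\pi_i$. This is a quadratic Weil number of norm $\ell_i$ if the reduction is potentially good, and is $\pm1$ or $\pm\ell_i$ otherwise.

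By Lemma \ref{lem:char}, $(\pi_1\pi_2)^{12}\equiv\lambda^{12}$ modulo a prime above $p$ in a field of degree at most $8$. For $A$ large, the congruence is an equality. Then $\pi_1$ generates the extension of $\mathfrak l_1$ to this field. So $\pi_1$ is a Weil number with a power in $K\setminus\Q$. It follows that $\pi_1\in K$ and that $\mathfrak l_1$ is principal, a contradiction.
\end{proof}

\section{Non-split Cartan images in class number one}

We write $a\lesssim b$ if $a\le C_\varepsilon p^\varepsilon b$ for every $\varepsilon>0$, with $C_\varepsilon$ depending only on $\varepsilon$.

Put $G=\mathrm{PGL}_2(\F_p)$. Let $X/\Q$ be the compactified modular curve of elliptic curves with a basis of the $p$-torsion up to scalars. The map $j\colon X\to\mathbb P^1$ is Galois with group $G$. There are two geometric components, both isomorphic to $X(p)$ and of genus $g\sim p^3/24$. For a non-cuspidal point $z$, let $h(z)$ be the absolute Weil height of $j(z)$, and put $H(z)=1+h(z)$.

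For $b$ prime to $p$, let $T_b$ be the correspondence of cyclic $b$-isogenies. Let $d_b$ be its degree, so that $b\le d_b\ll b\log(2b)$, and put $u_b=d_b^{-1/2}T_b$. Indices $b$ are always prime to $p$. Every $z'\in T_bz$ satisfies $H(z')\ll H(z)+\log b$.

We have $H^0(X_\C,\Omega^1)=\bigoplus_f\pi_f$, where $f$ runs over the newforms of weight $2$ on $\Gamma_0(p)$ and $\Gamma_0(p^2)$. Each $\pi_f$ is an irreducible representation of $G$ of dimension $p-1$, $p$ or $p+1$. The real algebra $\TT$ generated by the $T_b$ is the algebra of all real functions of $f$. We give it the inner product
$$
(s,t)=\frac{\Tr(st^\dagger\mid H^1(X_\C))}{4g}=\sum_fw_f\,s(f)t(f),\qquad w_f=\frac{\dim\pi_f}{2g}\asymp p^{-2},
$$
and write $|t|^2=(t,t)$. The trace also defines $(s,t)$ for arbitrary correspondences.

Let $\pair{\ }{\ }$ be the N\'eron--Tate pairing on $\operatorname{Jac}(X)(\overline\Q)\otimes\R$, normalized as the negative of the arithmetic intersection pairing, and let $\|\cdot\|$ be its norm. We identify a point $z$ with the class of $z$ minus a cusp on the same component. By the Manin--Drinfeld theorem, the choice of cusp does not matter. Let $z_f$ be the $f$-part of $z$. For divisors $D,D'$, define $c(D,D')\in\TT$ by
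$$
(t,c(D,D'))=\pair{tD}{D'},\qquad\text{that is,}\qquad c(D,D')(f)=w_f^{-1}\pair{D_f}{D'_f}.
$$

\subsection{Heights on the modular curve}

We use adelic line bundles as in \cite{YZ}. Intersection numbers, volumes and sums over places are normalized to be independent of the number field. For $s\in\TT$ with $s\ge0$, let $\Theta_s$ be the nef bundle on a component of $X$ obtained by pulling back the canonically metrized symmetric class with height $\frac12\pair{sz}z$. It has degree $g\,(s,1)$ and is invariant under $\mathrm{PSL}_2(\F_p)$. Let $\xi_0$ be the pull-back under $j$ of $\OO(1)$ with its Weil metric, scaled to have degree one on the component. It is nef, and $\xi_0^2=0$.

\begin{lemma}\label{lem:disc}
Let $z$ be non-cuspidal, let $e$ be the ramification index of $j$ at $z$, and put $u=(j-j(z))^{1/e}$. At each place $v$, the parameter $u$ identifies a neighbourhood $D_v$ of $z$ with the open disc of radius
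$$
r_v=\varepsilon_v\min\bigl\{|j(z)-w|_v^{1/e}:w\in\{0,1728\},\ w\ne j(z)\bigr\},
$$
where $\varepsilon_v=p^{-4}$ if $v\mid6p$ and $\varepsilon_v=1$ otherwise. We have $-\sum_v\log r_v\lesssim H(z)$.
\end{lemma}

\begin{proof}
The normalized pull-back of $X$ to the $u$-disc of radius $r_v/\varepsilon_v$ is \'etale. It splits if $v$ is archimedean. It also splits at finite $v\nmid6p$, by Abhyankar's lemma, since $j$ has good and tame reduction there. At $v\mid6p$, with residue characteristic $\ell$, an \'etale cover of degree $n$ splits once the radius is multiplied by $n^{-1}\ell^{-1/(\ell-1)}$; see \cite{DR}. The last claim follows from the product formula.
\end{proof}

Canonical metrics behave well on these discs. At a finite place, an analytic map from an open polydisc to a semistable Abelian variety has image in one residue class. So $c_1(\Theta_s)$ gives no mass to $D_v$, and on a product of two such discs every canonically metrized bundle has a generator of constant norm. At an infinite place, the mean value inequality gives
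\begin{equation}\label{eq:curv}
c_1(\Theta_s)\ll\max_fs(f)\cdot r_v^{-2}\,i\,du\wedge d\bar u\qquad\text{on }|u|<r_v/2.
\end{equation}

\begin{lemma}\label{lem:flat}
Put $\kappa=4g/|G|$. For every non-cuspidal $z$ and every $f$,
$$
|c(z,z)(f)-\kappa h(z)|\lesssim1.
$$
\end{lemma}

\begin{proof}
Take for $s$ the idempotent of $f$. Then $\Theta_s$ descends to the $j$-line. Let $\nu_v$ be its curvature measures, scaled to have mass one. The cusps have height zero, so
$$
c(z,z)(f)=\kappa\sum_v\int\log|j(z)-w|_v\,d\nu_v(w).
$$
At finite $v\nmid p$, the measure sits at the Gauss point and the integral is $\log^+|j(z)|_v$. At $v\mid p\infty$, the integral is at least $\log^+|j(z)|_v-O(\log p)$. This follows from the remarks above, applied to the disc around $z$, or to the disc around an elliptic point if $j(z)$ is within $p^{-20}$ of $0$ or $1728$. At $v\mid p$, the integral is at most $\log^+|j(z)|_v$, because the preimage of $|j|_v>1$ is a union of open discs.

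It remains to show that $\int\log^+|w|\,d\nu_\infty\lesssim1$. The measure $\nu_\infty$ is the image of $(\dim\pi_f)^{-1}\sum|F|^2$, summed over an orthonormal basis of $\pi_f$. Twisting $f$ by the quadratic character modulo $p$ does not change it, so we may assume that $f=\sum a_nq^n$ has level $p^2$. Take a basis of eigenvectors for $\tau\mapsto\tau+1$. At most two of them are invariant. These are power series in $e^{2\pi i\tau}$, and they contribute $O(1)$. The others are the normalizations of the $p-1$ forms
$$
\sum_{n\equiv a\ (p)}a_ne^{2\pi in\tau/p}\,d\tau/p\qquad(a\ne0).
$$
These are permuted by the diagonal torus, and they have squared norm $\gtrsim p^2$ because $L(1,\operatorname{Ad}f)\gtrsim1$; see \cite{HL}. There are $p^2-1$ cusps, permuted transitively by $G$, and $\log^+|j|\ll\operatorname{Im}\tau$ for $\operatorname{Im}\tau>1$. Hence the integral is
$$
\lesssim1+\sum_na_n^2\int_{1/p}^\infty ye^{-4\pi ny}\,dy\lesssim1.\qedhere
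$$
\end{proof}

We call a point of $X$ \emph{deep} if, at every place above $p$, its elliptic curve is potentially supersingular and all its non-zero $p$-torsion points have valuation $1/(p^2-1)$. This property is preserved by $G$ and by the $T_b$. For distinct points, let $i(z,z')\ge0$ be their normalized intersection number on the smooth model of $X$ over $\Z[1/p]$. We extend $i$ bilinearly. The next lemma is a form of Mumford's inequality.

\begin{lemma}\label{lem:mumford}
If $z\ne z'$ are deep, then
$$
\pair z{z'}\le-i(z,z')+O\bigl((H(z)+H(z')+\log p)/g\bigr).
$$
Consequently, if $n_z\ge0$ is supported on deep points with $H(z)\lesssim H$, then
\begin{equation}\label{eq:bessel}
\Bigl\|\sum n_zz\Bigr\|^2\lesssim H\Bigl(\sum n_z^2+\frac1g\Bigl(\sum n_z\Bigr)^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the two points lie on one component. Let $g_v$ be the Green function of $\mu_v=c_1(\xi_0)_v$, with mean zero for $\mu_v$. The Faltings--Hriljac formula gives
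$$
\pair z{z'}=\frac{2(h(z)+h(z'))}{|G|}-\sum_vg_v(z,z').
$$
The finite places not above $p$ contribute $i(z,z')$ to the sum.

Let $v\mid p$. The semistable model of $X(p)$ has $p+1$ Igusa components, permuted transitively by $\mathrm{PSL}_2(\F_p)$, and supersingular components, each stable under this group. A deep point reduces to a smooth point of the model on a supersingular component \cite[\S2.2]{EP}. The measure $\mu_v$ is uniform on the Igusa vertices. By symmetry, $g_v(z,\cdot)$ is constant on these vertices, so it vanishes on them. It is superharmonic elsewhere, and therefore non-negative.

Let $v\mid\infty$. By superharmonicity, it suffices to bound $g_v$ from below when $|j(z)|=|j(z')|=1$. There it differs by $O(1/g)$ from $2\pi\int_0^\infty(K_t(z,z')-1/\!\vol)\,dt$, where $K_t\ge0$ is the hyperbolic heat kernel and $\vol\asymp g$. By Selberg's bound $\lambda_1\ge3/16$, the integrand is $O(e^{-3t/16})$ for $t\ge2$. Cutting the integral at a large multiple of $\log p$ gives $g_v\ge-O(g^{-1}\log p)$.

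For \eqref{eq:bessel}, expand the square and use Lemma \ref{lem:flat} on the diagonal terms.
\end{proof}

\subsection{Geometry of the square of the modular curve}

A \emph{Hecke curve} is an irreducible curve in $(X\times X)_\C$ along which the two elliptic curves are isogenous. A \emph{Hecke orbit} $O$ is the reduced union of the translates of a Hecke curve under the diagonal action of $G$. Its degree over either factor is written $\deg O$. We first show that all other curves have large degree; compare \cite{CU}.

\begin{lemma}\label{lem:rigid}
An irreducible curve $C\subset(X\times X)_\C$ that is neither a fibre nor a Hecke curve has degree at least $p^{2.6}$ over both factors.
\end{lemma}

\begin{proof}
By \cite{Bu}, there is a prime non-residue $\ell\ll p^{1/6}$ modulo $p$. We claim that $U=T_\ell^2$ commutes with every geometric endomorphism of the Jacobian. Suppose that the Galois representations of $f$ and $f'$ have a common constituent on an open subgroup. Then either they are quadratic twists of each other \cite{Ri}, or both have CM. In the second case the CM field is $\Q(\sqrt{-p})$, in which $\ell$ is inert. So $a_\ell(f)^2=a_\ell(f')^2$ in both cases, which proves the claim.

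Suppose that $C$ has degree less than $p^{2.6}$ over, say, the first factor. For points $z,z_0$ of the source, the divisors $UC(z)+CU(z_0)$ and $CU(z)+UC(z_0)$ are linearly equivalent and have degree $o(p^3)$. The gonality of $X(p)$ is $\gg p^3$ by \cite{Ab}, so they are equal. As neither $UC$ nor $CU$ contains a fibre, $UC=CU$ as cycles.

Hence the finite set of $z$ for which $C(z)$ contains a cusp is stable under $U$. Since $U$ is \'etale away from the cusps, so is the finite set of non-cuspidal $z$ above which the normalization of $C$ ramifies. Every non-cuspidal $U$-orbit is infinite, and the same reasoning applies to the transpose of $C$. Thus $C$ is a finite \'etale correspondence of the open modular curves. It is therefore given by an element of the commensurator $\mathrm{PGL}_2^+(\Q)$.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $O$ be a Hecke orbit of degree $e$. If $e<p^2/3$, then $O=T_b$ for some $b\le e$. In all cases, $|(t,O)|\le e\,(e^{-1/2}+g^{-1/2})\,|t|$ for $t\in\TT$.
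\end{lemma}

\begin{proof}
For cyclic isogenies of degree $b$ prime to $p$, the Hecke curves are the components of the $\sigma T_b$ with $\sigma\in G$. A non-trivial conjugacy class in $G$ has at least $p(p-1)/2$ elements. If $p$ divides the degree of the cyclic isogeny, then the curve has degree at least $p$. It also singles out a line in $\F_p^2$, so $e\ge p(p+1)$.

On a component of $X\times X$ meeting $O$, adjunction and the Hurwitz formula give $O^2\ge-(2g-2)e$. Since $O^2=2e^2-2g(O,O)$, we get $(O,O)\le e+e^2/g$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:gram}
For $b,b'\le p^{3/2}$ we have $|(u_b,u_{b'})-\delta_{bb'}|\lesssim p^{-1}$. The Gram matrix of the $u_b$ with $b\le p^{1.1}$ differs from the identity by $O(p^{-1/3})$ in operator norm.
\end{lemma}

\begin{proof}
Let $1<k\le p^3$. The Lefschetz formula gives $\Tr T_k=O(d_k)-\operatorname{Fix}(T_k)$. A non-cuspidal fixed point comes from an endomorphism of degree $k$ that is scalar modulo $p$. Its trace $a$ satisfies $a^2\equiv4k\pmod{p^2}$ and $a^2<4k$. There are at most two such $a$, and each gives $\lesssim|G|\sqrt k/p$ fixed points, by the class number bound for the discriminant $(a^2-4k)/p^2$. Each cusp contributes at most $\sum\min(a,d)$, summed over $ad=k$ with $a\equiv d\pmod p$. Hence $|\Tr T_k|\lesssim p^2\sqrt k$. Now
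\begin{equation}\label{eq:mult}
T_bT_{b'}=\sum_{d\mid(b,b')}n_d\,T_{bb'/d^2}\qquad\text{with }0\le n_d\lesssim d,
\end{equation}
and the coefficient of $T_1$ is $\delta_{bb'}d_b$. This gives the first claim.

For $M\le p^{2.2}$, the same description shows that $T_k$ has a fixed point for at most $\lesssim p^{0.2}\sqrt M$ values of $k\le M$. Each $k$ arises in \eqref{eq:mult} from $\lesssim p^{1.1}/\sqrt k$ pairs $b,b'\le p^{1.1}$. So fixed points affect $\lesssim p^{1.3}$ entries of the matrix, and elsewhere the error is $\lesssim\sqrt{bb'}/g$. The Hilbert--Schmidt norm of the error is therefore $\lesssim p^{-0.35}$.
\end{proof}

\subsection{A Vojta inequality}

Let $X'$ and $X''$ be components of $X$, possibly equal, and put $S=X'\times X''$. For an adelic bundle $\bar N$ on $S$ we write $N$ for the underlying class. For $r\in\R$, the bundle $\bar N+r$ is the constant twist that raises all heights by $r$.

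We use two results from \cite{Yu} and \cite[\S5.2]{YZ}. Yuan's inequality says that $\avol(\bar L-\bar M)\ge\bar L^3-3\bar L^2\bar M$ for nef $\bar L$ and $\bar M$. Fujita approximation says that a big $\bar N$ pulls back, under some birational morphism, to $\bar L'+\bar D$, where $\bar L'$ is nef, $\bar D$ is effective, and $\bar L'^3$ is as close to $\avol(\bar N)$ as we like. We combine them as in \cite{Ch}.

\begin{lemma}\label{lem:siegel}
Let $\bar L$ be nef on $S$, and let $\xi$ be a nef adelic bundle of degree one on $X'$. Let $a>0$, and suppose that $\bar N=\bar L-a\xi$ has $N^2>0$. Let $k\ge a\xi^2$ satisfy $\bar N^3+3kN^2>0$. Then $\bar N+r$ is big whenever
$$
r>\frac{3k(\vol N-N^2)-\bar N^3}{3\vol N}.
$$
\end{lemma}

\begin{proof}
For $0\le s\le a$, put $\bar N_s=\bar L+k-s\xi$. Let $\bar D$ be effective on a birational model of $S$, and let $n\ge0$ be its degree on the generic fibre over $X'$. The projection formula gives
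$$
\bar D\cdot\bar N_s\cdot\xi=\bar D\cdot\bar L\cdot\xi+(k-s\xi^2)n\ge0.
$$
Suppose that $\bar N_s$ is big, and take a Fujita approximation $\bar L'+\bar D$. Then $\bar N_s^2\xi-\bar L'^2\xi=\bar D(\bar N_s+\bar L')\xi\ge0$. Yuan's inequality for $\bar L'-\delta\xi$ now gives
$$
\avol(\bar N_{s+\delta})\ge\avol(\bar N_s)-3\delta\,\bar N_s^2\xi\qquad(\delta>0).
$$
The derivative of $\bar N_s^3$ is $-3\bar N_s^2\xi\le0$, we have $\avol(\bar N_0)=\bar N_0^3$, and $\bar N_a^3>0$. Taking small steps from $0$ to $a$, we obtain
$$
\avol(\bar N+k)\ge\bar N_a^3=\bar N^3+3kN^2.
$$
The same argument with a constant in place of $\xi$ shows that subtracting $\delta$ lowers $\avol$ by at most $3\delta\vol N$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:vojta}
Let $z,z'$ be non-cuspidal points, with $z$ not CM. Assume that $z'$ is not isogenous to $z$, or that $z'=\sigma z$ with $\sigma\in G\setminus\{1\}$. Let $t\in\TT$ with $|t|\le1$, and let $W\ge\beta\ge p^{2.35}$ satisfy
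\begin{equation}\label{eq:hecke}
-W\deg O\le2g\,(t,O)\le\beta\deg O
\end{equation}
for every Hecke orbit $O$. Then, with $H=H(z)$ and $H'=H(z')$,
$$
\pair{tz}{z'}\lesssim\frac H\beta+\frac{\beta H'}g+\Bigl(\frac{WHH'}g\Bigr)^{1/3}+\frac{p^{1.7}\sqrt{HH'}}\beta.
$$
\end{proposition}

\begin{proof}
Let $S=X'\times X''$ contain $(z,z')$. The element $t$ is the orthogonal sum of a part preserving the components and a part exchanging them, and we keep the part that maps $X'$ to $X''$. After increasing $\beta$ and $W$ by a bounded factor, Lemma \ref{lem:orbit} allows us to perturb $t$. We may thus take $t$ and all parameters below to be rational.

\emph{Step 1: the line bundle.} Let $\bar P$ be the canonically metrized Poincar\'e class on $S$ with height $\pair{t\,\cdot}{\cdot}$. Put $\xi=g^{-1}\Theta_{t^2+1-|t|^2}$ on $X'$ and $\xi'=g^{-1}\Theta_1$ on $X''$. Both are nef of degree one. For $0<V\le g$, put
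$$
\alpha=\frac{g|t|^2+V}\beta\le\frac{2g}\beta,\qquad\bar N=\alpha\xi+\beta\xi'-\bar P.
$$
Then $N^2=2V$. The bundle $\bar L=(g^2/\beta)\xi+\beta\xi'-\bar P$ is nef, since it is pulled back from a non-negative quadratic form. We have $\bar N=\bar L-a\xi$ with $0<a\le g^2/\beta$.

By \eqref{eq:hecke} and symmetry, $N\cdot C\ge0$ for every Hecke curve $C\subset S$. Let $Z'=\sum a_CC$ be effective, without fibres or Hecke curves, and such that $N-Z'$ is pseudo-effective. Let $n_C$ be the degree of $C$ over $X''$. Then $\sum a_Cn_C\le\alpha$, so Lemma \ref{lem:rigid} gives
\begin{equation}\label{eq:small}
a_C\le\alpha p^{-2.6},\qquad(2g-2)\sum a_C^2n_C\le\mathcal E:=p^{6.4}\beta^{-2}.
\end{equation}
Since $C^2\ge-(2g-2)n_C$, we have $Z'^2\ge-\mathcal E$. Let $Z$ be the negative part of the Zariski decomposition of $N$, and take for $Z'$ its non-Hecke part. Then $Z^2=N\cdot Z\ge N\cdot Z'\ge Z'^2$, and hence
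\begin{equation}\label{eq:vol}
2V\le\vol N\le2V+\mathcal E.
\end{equation}

\emph{Step 2: a small section.} Let $\eta$ be a multiple of some $\Theta_s$, of degree one. By Lemma \ref{lem:flat}, its height is $\lesssim1/g$ at the points where $j$ is a root of unity. Equidistribution gives $\eta\cdot\xi_0\lesssim1/g$, and the Hodge index theorem gives $\eta^2\le2\eta\cdot\xi_0$. Applying this to averages of two such bundles, we see that all their mutual intersection numbers are $\lesssim1/g$. In particular,
\begin{equation}\label{eq:loss}
a\xi^2\mathcal E\lesssim p^{9.4}\beta^{-3}\le\beta.
\end{equation}

We expand $\bar N^3$. The terms without $\bar P$ are non-negative. The terms linear in $\bar P$ vanish, because $\bar P$ is flat of degree zero on the fibres, and the invariant classes underlying $\xi$ and $\xi'$ are the class of a cusp. The Deligne pairing of $\bar P$ with itself along either factor is $-2\Theta_{t^2}$. Therefore
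\begin{equation}\label{eq:cube}
-\bar N^3-\bar P^3\lesssim\beta.
\end{equation}

To bound $\bar P^3$, make the same construction with $(-t,W,g)$ in place of $(t,\beta,V)$, and call the result $\bar N_1$. This is allowed by \eqref{eq:hecke}. Consider the pairs in $S$ whose two $j$-invariants are roots of unity. The height for $\bar P$ averages to zero over the $\mathrm{PSL}_2(\F_p)$-translates of the first coordinate. So $\bar N_1$ has height $\lesssim W/g$ on a Zariski dense set. A big bundle has non-negative height outside a divisor, and $\vol N_1\ll g$. If $\bar N_1^3>0$, then Lemma \ref{lem:siegel} with $k=a\xi^2$, together with \eqref{eq:vol} and \eqref{eq:loss}, gives $\bar N_1^3\lesssim W$. Now \eqref{eq:cube} for $\bar N_1$ gives $\bar P^3\lesssim W$, and \eqref{eq:cube} for $\bar N$ gives $-\bar N^3\lesssim W$.

Apply Lemma \ref{lem:siegel} to $\bar N$, with $k$ slightly larger than $a\xi^2+\max(0,-\bar N^3)/N^2$. We find that $\bar N+r$ is big for some $0<r\lesssim W/V$. So some multiple $n(\bar N+r)$ has a non-zero section $\Phi$ of norm at most one at every place.

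\emph{Step 3: forced vanishing.} Put $\mu=\pair{tz}{z'}$. Fix $\varepsilon>0$. We may assume that $\mu\ge p^\varepsilon(H/\beta+\beta H'/g)$ and that $p$ is large in terms of $\varepsilon$. Lemma \ref{lem:flat} gives $\mu\lesssim\sqrt{HH'}$. If $\mu\le p^\varepsilon W/g$, then $\mu^3\lesssim p^\varepsilon WHH'/g$ and we are done. Otherwise we take $V\asymp p^\varepsilon W/\mu$, so that $r=o(\mu)$.

Let $\Sigma\subset S$ be the orbit of $(z,z')$ under $\mathrm{PSL}_2(\F_p)$. It has $|G|/2$ points. By Lemma \ref{lem:flat}, each has height $-(1+o(1))\mu$ for $\bar N+r$. At such a point take the parameters $u,u'$ of Lemma \ref{lem:disc}, and shrink the archimedean discs by a factor $p^{-2}$. By \eqref{eq:curv}, $\bar N$ has a generator on each archimedean bidisc whose log-norm varies by $O(\beta/g)$. At the finite places it has a generator of constant norm.

Choose weights $1\le R\lesssim H$ and $1\le R'\lesssim H'$ that bound $-\sum_v\log r_v$ for the two points. Let $\ord$ be the order of vanishing in which $u$ has weight $R$ and $u'$ has weight $R'$. Apply Cauchy's inequalities and the product formula to the coefficient of a monomial of least weight in $\Phi$. This gives $\ord\Phi\ge(1-o(1))n\mu$.

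Let $Z$ be the average of $n^{-1}\operatorname{div}\Phi$ over $\mathrm{PSL}_2(\F_p)$. It is numerically equivalent to $N$, and $\ord Z\ge(1-o(1))\mu$ at each point of $\Sigma$. Remove the fibres and the Hecke curves from $Z$, and call the result $Z'$. By invariance, the two fibres through a point of $\Sigma$ have multiplicities $O(\alpha/g)$ and $O(\beta/g)$ in $Z$. A Hecke curve through the point exists only if $z'=\sigma z$. It is then the graph of a conjugate of $\sigma$, with multiplicity $O(\alpha/p^2)=O(\beta/g)$. So we lose $O(\alpha R/g+\beta R'/g)=o(\mu)$, and $\ord Z'\ge\mu/2$ on $\Sigma$.

\emph{Step 4: the zero estimate.} We argue as in Dyson's lemma \cite{Vo89}. Two curves without a common component meet at a point with multiplicity at least the product of their orders divided by $RR'$. For a component $C$ of $Z'$, the derivative of its equation in the second variable is a non-zero section of $\OO(C)\otimes\Omega^1_{X''}$ on $C$. This bundle has degree $C^2+(2g-2)n_C$, and the derivative has order at least $\ord C-R'$. Summing over all pairs of components and using \eqref{eq:small}, we get
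$$
Z'^2+\mathcal E\ge\sum_\Sigma\frac{\ord Z'\,(\ord Z'-\alpha p^{-2.6}R')}{RR'}\gtrsim\frac{g\mu^2}{HH'}.
$$
On the other hand, $Z'^2\le N\cdot Z'\le N\cdot Z=2V$. Thus $g\mu^2\lesssim HH'(p^\varepsilon W/\mu+\mathcal E)$, which proves the proposition.
\end{proof}

\subsection{Comparison with a Heegner divisor}

Let $K$ have class number one. Suppose that $E/K$ has no CM and that its mod $p$ image lies in a non-split Cartan subgroup. Fix $E_0/K$ with CM by $\OO$, and let $\rho_0$ be its mod $p$ character. By Lemma \ref{lem:char}, $\rho^{12}=\rho_0^{12}$.

Identify $E[p]$ and $E_0[p]$ with $\OO/p$, and choose a basis. This gives deep points $x,y\in X$ and a torus $T=(\OO/p)^\times/\F_p^\times\subset G$. Put
$$
Y=\sum_{\tau\in T[12]}\tau y,\qquad Z=\sum_{\tau\in T}\tau x,\qquad H=H(x).
$$
The points $\tau x$ and the points of the divisors $T_b\tau x$ with $b>1$ are all distinct, because $E$ has no CM. For $\sigma\in\Gal(\overline\Q/K)$ we have
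\begin{equation}\label{eq:galois}
\sigma x=\rho(\sigma)x,\qquad\sigma Y=\rho(\sigma)Y.
\end{equation}

\begin{lemma}\label{lem:H}
We have $H\gtrsim p^2$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$ and put $R=p^{1-\varepsilon}$. There are $\gg R^2/\log R$ elements $\lambda\in\OO$ with $|\lambda|\le R$ whose norm is a split prime $\ell\ge5$. A Frobenius element at $(\lambda)$ acts on $E[p]$ as $\omega\lambda$, with $\omega^{12}=1$. If $E$ is potentially multiplicative there, then $\omega\lambda\in\F_p$, and this leaves $O(R)$ possibilities for $\lambda$. Otherwise $\Tr(\omega\lambda)\equiv a\pmod p$, where $|a|\le2R$ is the trace of Frobenius of a reduction $\tilde E/\F_\ell$.

For fixed $\omega$, the pairs $(\lambda,a)$ satisfying this congruence form a lattice of index $p$ in $\OO\times\Z$. If $m$ is its second minimum, then $O(R+R^2/m+R^3/p)$ of its points lie in our range. Suppose that $m\le p^\delta$, with $\delta$ a small absolute constant. Two short independent vectors then give $\omega\equiv\gamma\pmod p$, where $\gamma\in K$ has numerator and denominator $p^{O(\delta)}$. The congruence $\gamma^{12}\equiv1$ forces $\gamma\in\OO^\times$.

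Hence $\omega$ is a unit of $\OO$ for $\gg R^2/\log R$ primes $(\lambda)$. For these, $a=\Tr(\omega\lambda)$, since $4R<p$. So $\tilde E$ is ordinary, and its endomorphism ring is an order of $K$ of some conductor $b\le2R$, prime to $\ell$. It has a cyclic $b$-isogeny to a curve with endomorphism ring $\OO$. As Frobenius is not scalar on the $p$-torsion, $(\OO/p)^\times$ acts on the isogenous curve through $T$.

Let $D$ be the sum of all points of $X$ with CM by $\OO$ on which $(\OO/p)^\times$ acts through $T$. It has degree $O(p)$. By Deuring's lifting theorem, at every place above $(\lambda)$, each $T_b\tau x$ contains a point congruent to a point of $D$. All these points are defined over a field with bounded ramification at $\ell$. Put $U=\sum_{b\le2R}d_b^{-1}T_b$. Summing over the primes, we obtain $i(UZ,D)\gtrsim pR$.

Suppose that $H\le p^{2-\varepsilon}$. The total error when Lemma \ref{lem:mumford} is applied to $\pair{UZ}D$ is $\lesssim RH/p$, which is negligible. So $pR\lesssim\|UZ\|\,\|D\|$. By \eqref{eq:bessel}, $\|UZ\|^2\lesssim pH$ and $\|D\|^2\lesssim p$. Thus $R^2\lesssim H$.
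\end{proof}

\begin{lemma}\label{lem:self}
We have $\sum_{\tau\in T\setminus\{1\}}|c(x,\tau x)|^2\lesssim p^{-0.04}H^2$.
\end{lemma}

\begin{proof}
Put $B=p^{1.05}$, and let $\tau\ne1$. Let $t$ be a unit vector orthogonal to the $u_b$ with $b\le B$. By Lemma \ref{lem:orbit}, condition \eqref{eq:hecke} holds with $\beta=W=p^{2.48}$. Proposition \ref{prop:vojta} and Lemma \ref{lem:H} give $\pair{tx}{\tau x}\lesssim p^{-0.52}H$. By Lemma \ref{lem:gram}, it remains to bound $\sum_{\tau\ne1}\sum_{b\le B}\pair{u_bx}{\tau x}^2$.

Take $t=-u_b/2$, $\beta=p^{2.38}$ and $W=3g$. The lower bound in \eqref{eq:hecke} follows from Lemma \ref{lem:orbit}, and so does the upper bound if $\deg O\ge p^{5/4}$. For smaller degrees we have $O=T_{b'}$, and the upper bound follows from Lemma \ref{lem:gram}. Proposition \ref{prop:vojta} bounds $-\pair{u_bx}{\tau x}$, and Lemma \ref{lem:mumford} bounds $\pair{u_bx}{\tau x}$. The result is
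$$
|\pair{u_bx}{\tau x}|\lesssim p^{-0.62}H.
$$

Now put $U=\sum_{b\le B}u_b$. By \eqref{eq:bessel}, $\|UZ\|^2\lesssim p^{2.15}H$ and $\|Z\|^2\lesssim pH$. So
$$
\Bigl|\sum_{\tau\in T}\sum_{b\le B}\pair{u_bx}{\tau x}\Bigr|=\frac{|\pair{UZ}Z|}{p+1}\lesssim p^{0.575}H.
$$
By Lemmas \ref{lem:flat} and \ref{lem:mumford}, the positive terms on the left add up to $\lesssim H$. Hence the sum of the absolute values is also $\lesssim p^{0.575}H$. The required sum of squares is therefore $\lesssim p^{-0.045}H^2$.
\end{proof}

\begin{proposition}\label{prop:rank}
Put $c_\tau=c(x,\tau Y)$. If $s\in\TT$ satisfies $\max_f|s(f)|\ll1$, then
$$
\sum_{\tau\in T}(sc_\tau,c_\tau)=\kappa H\pair{sY}Y+O(p^{-1/60}H).
$$
\end{proposition}

\begin{proof}
The $f$-part of $\operatorname{Jac}(X)(\overline\Q)\otimes\C$ is $\pi_f\otimes M_f$. Here $M_f$ is the $f$-eigenspace in $A_f(\overline\Q)\otimes\C$, and $A_f$ is the Abelian variety attached to $f$. Every character $\chi$ of $T$ occurs at most once in $\pi_f$. By \eqref{eq:galois}, the components $x_{f,\chi}$ and $Y_{f,\chi}$ both lie in $\pi_f^\chi\otimes M_f^{\chi\rho}$, where the second exponent denotes the Galois eigenspace. Moreover, $Y_{f,\chi}$ is a bounded multiple of a Heegner point for $f$ and a ring class character of conductor dividing $p$.

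We use Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne}: if $f$ has no CM and a Heegner point in the eigenspace of a ring class character is non-zero, then that eigenspace of $M_f$ has dimension one. So $x_{f,\chi}$ and $Y_{f,\chi}$ are linearly dependent whenever $f$ has no CM. For such $f$, Parseval's identity on $T$ gives
$$
\sum_\tau\pair{x_f}{\tau Y_f}^2=(p+1)\sum_\chi\|x_{f,\chi}\|^2\|Y_{f,\chi}\|^2=\sum_\tau\pair{x_f}{\tau x_f}\pair{Y_f}{\tau Y_f}.
$$
The number of CM forms is at most the class number of $\Q(\sqrt{-p})$. For each of them, the two outer sums are $\lesssim pw_f^2H$ by Lemma \ref{lem:flat}. Multiplying by $s(f)/w_f$ and summing over $f$, we find
\begin{equation}\label{eq:parseval}
\sum_\tau(sc_\tau,c_\tau)=\sum_\tau\bigl(s\,c(x,\tau x),c(Y,\tau Y)\bigr)+O(p^{-1/3}H).
\end{equation}
By Lemma \ref{lem:flat}, the term $\tau=1$ on the right differs from $\kappa H\pair{sY}Y$ by $\lesssim1$.

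For the other terms we use the Gross--Zagier formula \cite[Theorem 1.2]{YZZ}. Up to a constant depending on $K$, it expresses the height of the Heegner point attached to $f$, a ring class character $\psi$ and a unit vector of $\pi_f$ as
$$
\frac{L'(f/K,\psi,1)}{\vol(X)\,L(1,\operatorname{Ad}f)}
$$
times normalized local toric integrals. These equal $1$ away from $p\Delta$, and they are $O(1)$ at the primes dividing $p\Delta$, where the torus is compact. So $\|Y_{f,\chi}\|^2\lesssim p^{-3}|L'(f/K,\psi,1)|$, where $\psi$ depends only on $\chi$. This $L$-function has conductor $O(p^4)$. The approximate functional equation and the large sieve for level $p^2$ \cite{DFI} give $\sum_f|L'(f/K,\psi,1)|^2\lesssim p^2$. Therefore
$$
\sum_\tau|c(Y,\tau Y)|^2=(p+1)\sum_{f,\chi}w_f^{-1}\|Y_{f,\chi}\|^4\lesssim1.
$$
By Lemma \ref{lem:self} and the Cauchy--Schwarz inequality, the terms $\tau\ne1$ in \eqref{eq:parseval} contribute $\lesssim p^{-0.02}H$.
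\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Proposition \ref{prop:easy}, it suffices to show that $p$ is bounded in the situation of the previous subsection. Fix a prime $\ell\ge5$ that is inert in $K$, and put $s=T_{\ell^2}$.

The points of $sY$ have CM by the order of conductor $\ell^2$, so they are distinct from those of $Y$. At every place above $\ell$, the curve $E_0$ is potentially supersingular, and each subgroup of order $\ell^2$ reduces to the kernel of multiplication by $\ell$. Hence every point of $sy$ is congruent to $y$. The ramification at $\ell$ of the fields of definition is bounded independently of $p$, so $i(sY,Y)\gg1$. Lemma \ref{lem:mumford} gives $-\pair{sY}Y\gg1$. Applying Proposition \ref{prop:rank} to $s$ and to $1$, we get
\begin{equation}\label{eq:negative}
-\sum_\tau(sc_\tau,c_\tau)\gg H,\qquad\sum_\tau|c_\tau|^2\lesssim H.
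\end{equation}

We now show that the first sum cannot be so negative. Put $B=p^{3.05}/H$, so that $B\lesssim p^{1.05}$ by Lemma \ref{lem:H}. Let $t$ be a unit vector orthogonal to the $u_b$ with $b\le B$; there is no condition if $B<1$. By Lemma \ref{lem:orbit}, condition \eqref{eq:hecke} holds with $\beta=W=p^{1.48}\sqrt H$. Proposition \ref{prop:vojta}, applied to $x$ and each point of $\tau Y$, gives
$$
(t,c_\tau)\lesssim p^{-1/2-1/150}\sqrt H.
$$
For $b\le B$, put $\gamma_{\tau,b}=(u_b,c_\tau)=\pair{u_bx}{\tau Y}$. Lemma \ref{lem:mumford} gives $\gamma_{\tau,b}\lesssim\sqrt b\,H/g$, and so
$$
\sum_\tau\sum_{b\le B}\max(0,\gamma_{\tau,b})^2\lesssim pB^2H^2g^{-2}\ll p^{1.1}\lesssim p^{-0.9}H.
$$
Put $n_\tau=\sum_{b\le B}\max(0,-\gamma_{\tau,b})\,u_b$. The last two estimates and Lemma \ref{lem:gram} show that
$$
\sum_\tau|c_\tau+n_\tau|^2\lesssim p^{-1/75}H.
$$

By \eqref{eq:mult}, both $n_\tau$ and $sn_\tau$ are non-negative combinations of the $u_b$ with $b\le p^{1.1}$. Lemma \ref{lem:gram} therefore gives $-(sn_\tau,n_\tau)\le O(p^{-1/3})|n_\tau|^2$. It follows that
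$$
-\sum_\tau(sc_\tau,c_\tau)\lesssim p^{-1/150}H.
$$
For large $p$, this contradicts \eqref{eq:negative}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Suppose that $p$ is large and that $\rho_{E,p}$ is not surjective. By \cite{Ma,Se81,BPR}, the image lies in the normalizer of a non-split Cartan subgroup $C$. Complex conjugation does not map into $C$. So the preimage of $C$ defines an imaginary quadratic field $K$, which is unramified at $p$ by Lemma \ref{lem:local}.

Let $\ell\ge5$ be another prime. The image of inertia at $\ell$ is cyclic of order $1$, $2$, $3$, $4$ or $6$ and lies in $\mathrm{SL}_2(\F_p)$. Its order is $4$ exactly for types III and III$^*$. Since $C$ contains $-1$ and every element of odd order in the normalizer, $K$ is unramified at $\ell$ for all other types. Hence the discriminant of $K$ divides $24\,m(E)$. Theorem \ref{thm:K}, applied to $E_K$, gives $p\le(24\,m(E))^A$.
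\end{proof}

\begin{remark}
The proof uses \eqref{eq:galois} for a positive proportion of the characters of $T$. If $x$ belongs to a field $K$ of large discriminant, it shares only boundedly many Galois eigenspaces with a Heegner point of small discriminant. The resulting correlation is then too small for Proposition \ref{prop:vojta}. This is why $m(E)$ remains in Theorem \ref{thm:Q}.
\end{remark}

\begin{example}
Let $E$ be a curve without CM of the form $y^2=x^3+a^2x+b$, with $a,b\in\Q$. Then $j(E)-1728=-1728\cdot27b^2/(4a^6+27b^2)$. If this has positive valuation at a prime $\ell\ge5$, that valuation is $2v_\ell(b)-6v_\ell(a)$, which is even. So $m(E)=1$, although $E$ may have additive reduction at any prescribed finite set of primes. For all these curves and all $p>24^A$, a number field over which $E$ acquires a subgroup $C_p\times C_p$ has degree divisible by $(p^2-1)(p^2-p)$.
\end{example}

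\begin{thebibliography}{99}
\bibitem{Ab} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), 1005--1011.
\bibitem{BPR} Yu. Bilu, P. Parent and M. Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier 63 (2013), 957--984.
\bibitem{Bo} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982), 255--296.
\bibitem{BN} P. Bruin and F. Najman, \emph{Fields of definition of elliptic curves with prescribed torsion}, Acta Arith. 181 (2017), 85--95.
\bibitem{Bu} D. A. Burgess, \emph{The distribution of quadratic residues and non-residues}, Mathematika 4 (1957), 106--112.
\bibitem{Ch} H. Chen, \emph{Differentiability of the arithmetic volume function}, J. London Math. Soc. 84 (2011), 365--384.
\bibitem{CU} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003), 47--83.
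\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's Last Theorem}, J. Reine Angew. Math. 490 (1997), 81--100.
\bibitem{DL} N. Dogra and S. Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. 380 (2021), 393--448.
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions II}, Invent. Math. 115 (1994), 219--239.
\bibitem{DR} B. Dwork and P. Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256 (1979), 199--213.
\bibitem{EP} B. Edixhoven and P. Parent, \emph{Semistable reduction of modular curves associated with maximal subgroups in prime level}, arXiv:1907.02418.
\bibitem{Fl} E. Florit, \emph{Non-split Cartan curves and a characterization of fake elliptic curves}, arXiv:2608.03934.
\bibitem{FL} L. Furio and D. Lombardo, \emph{Serre's uniformity question and proper subgroups of $C_{ns}^+(p)$}, arXiv:2305.17780.
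\bibitem{GP} N. Garcia-Fritz and H. Pasten, \emph{Effective Mordell for curves with enough automorphisms}, arXiv:2503.10443.
\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994), 161--181.
\bibitem{Kr} A. Kraus, \emph{Une remarque sur les points de torsion des courbes elliptiques}, C. R. Acad. Sci. Paris 321 (1995), 1143--1146.
\bibitem{LV} E. Larson and D. Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu 13 (2014), 517--559.
\bibitem{Le} P. Lemos, \emph{Serre's uniformity conjecture for elliptic curves with rational cyclic isogenies}, Trans. Amer. Math. Soc. 371 (2019), 137--146.
\bibitem{Ma} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.
\bibitem{Mo} F. Momose, \emph{Isogenies of prime degree over number fields}, Compositio Math. 97 (1995), 329--348.
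\bibitem{Mu} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965), 1007--1016.
\bibitem{Ne} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in: $L$-functions and Galois representations, Cambridge Univ. Press, 2007, 471--547.
\bibitem{Pa} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, arXiv:1606.09553.
\bibitem{Ri} K. Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. 253 (1980), 43--62.
\bibitem{Se72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.
\bibitem{Se81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.
\bibitem{Vo89} P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. 98 (1989), 107--113.
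\bibitem{Vo91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991), 509--548.
\bibitem{We} A. Weiss, \emph{The least prime ideal}, J. Reine Angew. Math. 338 (1983), 56--94.
\bibitem{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008), 603--649.
\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.
\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.
\bibitem{Zy} D. Zywina, \emph{On the surjectivity of mod $\ell$ representations associated to elliptic curves}, arXiv:1508.07661.
\end{thebibliography}

\end{document}
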